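\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,stmaryrd,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\E}{\mathscr{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\El}{\mathsf{El}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\Disp}{\mathsf{Disp}}
\newcommand{\Rel}{\mathsf{Rel}}
\newcommand{\Sec}{\mathsf{Sec}}
\newcommand{\Prem}{\mathsf{Prem}}
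\newcommand{\Concl}{\mathsf{Concl}}
\newcommand{\type}{\ \mathsf{type}}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Higher inductive-inductive types in higher toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{higher inductive-inductive type} is specified by a list of sorts,
point constructors and path constructors, each of which may refer to all the
earlier ones. We prove that such types exist in every type-theoretic model
topos, and that the univalent universes of the model are closed under them.
Every Grothendieck $(\infty,1)$-topos is presented by a model of this kind.

Our signatures may be infinitary, may identify sorts, and may use path
induction and the eliminators of previously defined types anywhere in a
constructor. They include all the signatures of Kaposi and Kov\'acs. The
computation rules hold up to a path in general, and judgmentally on an initial
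segment of the signature that uses no eliminators.

The main tool is the notion of \emph{loose algebra}, in which the eliminators
occurring in a signature are interpreted as free operations. Loose algebras are
the models of a limit theory, and every fibrant one can be deformed into an
algebra in the type-theoretic sense.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Higher inductive types supply homotopy type theory with its free
constructions~\cite{hottbook}. The circle is generated by a point and a loop,
and the propositional truncation of $A$ by a map from $A$ and a path between
any two of its own elements. In more elaborate examples the generators depend
heavily on one another. The torus has a constructor of type
$\Id(p\cdot q,q\cdot p)$, which can be written down only after concatenation has
been defined by path induction. The Cauchy reals are generated simultaneously
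with a closeness relation indexed by pairs of reals; such a definition is called
\emph{inductive-inductive}.

Kaposi and Kov\'acs~\cite{kk} gave a general language of signatures for higher
inductive-inductive types and computed an induction principle from each
signature. They left open the existence of algebras satisfying these principles.
The purpose of this paper is to construct such algebras in all Grothendieck
$(\infty,1)$-toposes, inside the universe that contains their parameters.

Our starting point is the work of Lumsdaine and Shulman~\cite{ls}, who
interpret many higher inductive types in model categories as initial algebras
for cell monads. They list four remaining problems: closure of universes,
constructors that involve concatenation or other eliminators, a general
syntactic scheme, and generalizations such as indexed and inductive-inductive
definitions. Shulman~\cite{shulman} later found strict univalent universes for
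every Grothendieck $(\infty,1)$-topos, and named their closure under higher
inductive types as the principal question still open. His theorem does not give
closure even under pushouts or $\mathsf W$-types.

Parts of these problems have been solved in particular settings. Cubical models
have universes closed under higher inductive types~\cite{chm}, including a
scheme of indexed ones~\cite{ch}. The cubical method also applies to simplicial
sets~\cite{chs}, following a suggestion of Swan, and it underlies the
constructive sheaf models of~\cite{crs,chos}. Under uniqueness of identity
proofs there is a full theory of quotient inductive-inductive
types~\cite{acdkf,kka,kok}. Without that assumption, Capriotti and
Sattler~\cite{cs} construct higher categories of algebras for signatures, and
Uemura~\cite{uemura} studies finitary higher inductive types in
$(\infty,1)$-categories through limit theories. We know of no earlier
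construction of a univalent model of all Kaposi--Kov\'acs signatures, even in
simplicial sets.

There are three main obstacles.
\begin{enumerate}
\item Initial algebras are found in categories of strict homomorphisms. But a
function between types preserves path induction only up to homotopy, so a
signature that uses path induction has no evident category of this
kind.\label{o1}
\item The context of parameters is usually large, since it mentions a universe.
Fibrant replacement over a large base can produce large fibres.\label{o2}
\item If we replace a large algebra by an equivalent small one, we lose its
judgmental computation rules.\label{o3}
\end{enumerate}

After recalling the models in \S\ref{sec:toposes}, we define signatures in
\S\ref{sec:sig} and their induction principles in \S\ref{sec:alg}. We address
\eqref{o1} in \S\ref{sec:loose} by letting an algebra interpret every occurrence
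of an eliminator however it likes, subject only to typing and substitution.
These \emph{loose algebras} have a good category of strict homomorphisms. Since
the possible values of an eliminator form a contractible type, nothing has
changed up to homotopy: in \S\ref{sec:straight} we deform any fibrant loose
algebra into one that uses the actual eliminators of the model.

In \S\ref{sec:initial} we construct a loose algebra with a strict induction
principle that survives every pullback. Over a small base it can be compared
with a small algebra having the same property. By univalence these local
comparisons suffice, and in \S\ref{sec:induction} we use them to overcome
\eqref{o2}. For \eqref{o3}, in \S\ref{sec:judg} we apply a \emph{cofibrant}
replacement, which commutes with pullback and therefore preserves the size of
fibres. In \S\ref{sec:kk} we pass to the formulation of Kaposi and Kov\'acs. The
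results are collected in \S\ref{sec:summary}.

\begin{rmk}
Several ingredients are borrowed. The use of algebraic fibrancy to obtain strict
sections comes from~\cite{ls}, as does the separate treatment of fibrations and
acyclic cofibrations in the proof of stability. The diagram models are those
of~\cite{invdia}. Sattler's notes~\cite{sattler} read the translations
of~\cite{kk} as interpretations in such models and compare variants of them;
\S\ref{sec:alg} and \S\ref{sec:kk} take the same point of view. The description
of acyclic fibrations by partial elements is familiar from~\cite{cchm,gs}.
Extending an acyclic fibration by pushforward is an idea of Joyal used
in~\cite{kl}. As is customary, we treat syntax algebraically, as the initial
model of a generalized algebraic theory~\cite{cartmell}.
\end{rmk}

Some questions are not settled here.
\begin{itemize}
\item Our models are less general than the excellent model categories
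of~\cite{ls}, which need not have universes. We recover all the type formers in
the summary of that paper, but do not compare signatures with arbitrary cell
monads.
\item Inside a signature, eliminators compute only up to a path, as
in~\cite{kk}. For constructors that depend on an eliminator, we obtain
computation rules only up to a path.
\item Our type formers and eliminators are indexed by universe levels. We do not
make the choices at different levels agree judgmentally.
\item We do not treat higher inductive-recursive types.
\end{itemize}

\section{Model toposes and universes}\label{sec:toposes}

Throughout, $\E$ is a \textbf{type-theoretic model topos} in the sense
of~\cite{shulman}, where it is proved that every Grothendieck
$(\infty,1)$-topos is presented by one. In particular:
\begin{enumerate}[label=(E\arabic*)]
\item $\E$ is a Grothendieck topos with a cofibrantly generated, right proper
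model structure whose cofibrations are the monomorphisms.\label{E1}
\item The model structure is simplicial, and copowers are stable under
pullback.\label{E2}
\end{enumerate}
Put $I=\Delta^1\otimes 1$. By~\ref{E2}, the pushout product of $\partial I\to I$
with an acyclic cofibration is an acyclic cofibration, as is that of an endpoint
$1\to I$ with any monomorphism. By~\ref{E1}, pushforward along any map preserves
acyclic fibrations, and pushforward along a fibration preserves fibrations.

We fix a site for $\E$ and sufficiently large inaccessible cardinals
$\kappa_0<\kappa_1<\cdots$. A sheaf is \textbf{$n$-small} if its values have
cardinality less than $\kappa_n$. A map is $n$-small if its pullback to any
$n$-small object has $n$-small domain. We take $\kappa_0$ to exceed the sizes of
the site, of $I$, and of the generating cofibrations and acyclic cofibrations.
The $n$-small maps include the monomorphisms and are closed under pullback,
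composition and dependent product. \textbf{Bounded} means $n$-small for some
$n$.

By~\cite[\S\S5--6]{shulman} there are fibrations
$\pi_n:\widetilde U_n\to U_n$ with the first two of the following properties.
\begin{enumerate}[label=(U\arabic*)]
\item $\pi_n$ is $n$-small and univalent, and $U_n$ is fibrant and
$(n+1)$-small.\label{U1}
\item If $E\to Y$ is an $n$-small fibration and $X\subseteq Y$, then every
pullback square from $E|_X\to X$ to $\pi_n$ extends to a pullback square from
$E\to Y$ to $\pi_n$.\label{U2}
\item $\pi_n$ is the pullback of $\pi_{n+1}$ along a monomorphism
$U_n\to U_{n+1}$.\label{U3}
\end{enumerate}
To obtain~\ref{U3}, successively replace $U_{n+1}$ by
$U_{n+1}\times\Omega^{U_n}$, whose projection to $U_{n+1}$ is an acyclic
fibration. We call a pullback square to $\pi_n$ a \textbf{code}.

A type in context $\Delta$ is a map from $\Delta$ to some $U_n$.
Using~\ref{U2}, we choose codes for $1$, $\Sigma$, $\Pi$, and ordinary and
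dependent path types, compatibly with the inclusions of universes. Here a path
is a map out of $I$. This gives a model of type theory with function
extensionality and cumulative univalent universes, which we call the
\textbf{ambient} type theory. All its contexts are bounded. A type is
contractible exactly when its fibration is acyclic.

We need a second interval that is itself a type. Let $\JJ$ be the subobject
classifier of $\E$, with $0=\bot$, $1=\top$ and the operation $\wedge$. It is
injective, so $\JJ\to1$ is an acyclic fibration. By 2-out-of-3, the two
pushout-product properties of $I$ stated above hold also for $\JJ$. Hence
$X^\JJ$ is a path object for any fibrant $X$.

For $q:Y\to Z$, let $Y^+_Z$ be the partial map classifier of $Y$ in $\E/Z$. An
\textbf{extension operator} on $q$ is a retraction of $Y\to Y^+_Z$ over $Z$.
Equivalently, it assigns to each $X\to Z$, with a lift to $Y$ over a subobject
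of $X$, an extension of this lift to $X$, naturally in $X$. Since $Y\to Y_Z^+$
is monic, $q$ has an extension operator if and only if it is an acyclic
fibration.

Call a fibration \textbf{essentially $n$-small} if it is fibrewise equivalent to
an $n$-small fibration.

\begin{lem}\label{lem:local}
A fibration $E\to Y$ is essentially $n$-small if its pullback to every $n$-small
object over $Y$ is.
\end{lem}
\begin{proof}
By univalence, $P=\sum_{B:U_n}(B\simeq E)$ is a family of propositions over $Y$.
Consider a lifting problem from a generating cofibration $K\to L$ to $P\to Y$.
The pullback of $P$ to $L$ has a section by hypothesis, so it is an acyclic
fibration and the problem has a solution. Thus $P\to Y$ is an acyclic fibration,
and has a section.
\end{proof}

For $k=0,1,2$, let $\E_k$ be the topos of chains $X_k\to\dots\to X_0$ in $\E$,
with the Reedy model structure. Cofibrations, weak equivalences and small maps
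are defined levelwise. A map $X\to Y$ is a fibration if $X_0\to Y_0$ and each
$X_i\to X_{i-1}\times_{Y_{i-1}}Y_i$ are fibrations; it is then a levelwise
fibration. Thus \ref{E1} and~\ref{E2} hold in $\E_k$. We regard objects of $\E$,
including $I$ and $\JJ$, as constant chains.

By~\cite{invdia}, $\E_k$ has fibrant univalent universes $\cU_m$ whose
successive levels are given by the telescope
\[ A:U_m;\qquad D:A\to U_m;\qquad R:\textstyle\prod_{x:A}\bigl(D(x)\to U_m\bigr). \]
They satisfy \ref{U1}--\ref{U3}; for~\ref{U2}, extend codes one level at a time.
Forgetting the top level is pullback to a subterminal object, so it preserves
all dependent products. Pushforward along a pullback of a constant map is
computed levelwise, by the Beck--Chevalley condition.

We write $(a,a^D,a^R)$ for the components of a type of $\E_2$. For a constant
type $K$ we use the usual codes
\begin{align*}
(\textstyle\sum_a b)^D(x,y)&=\textstyle\sum_{u:a^D(x)}b^D(x,u,y),&
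(\textstyle\prod_K b)^D(f)&=\textstyle\prod_{k:K}b^D(k,fk),
\end{align*}
and $\Id_a(t,u)^D(p)$ is the type of dependent paths from $t^D$ to $u^D$ over
$p$. The formulas at the next level are analogous.

\section{Signatures}\label{sec:sig}

Fix a bounded object $\Gamma$ of $\E$, the context of parameters, and a level
$n$. Fix also a countable collection of ambient contexts
$\Xi=\Gamma.K_1\cdots K_r$, of types over them, and of terms, closed under the
structural rules. We require all these types, including the $K_i$, to lie in
$U_n$, and the collection to contain $\JJ,0,1,\wedge$. Its members are called
\textbf{external}. For instance, we may take everything of level $n$ definable
in a countable syntax. Note that $\Gamma$ itself need not be $n$-small.

The language of signatures is a dependent type theory with contexts
$\Xi\mid\Theta$. Here $\Xi$ is external and $\Theta$ is a telescope of types of
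the language. Its \textbf{basic rules} provide:
\begin{itemize}
\item substitution for both kinds of variable;
\item a unit type and $\Sigma$-types, with $\beta$- and $\eta$-rules;
\item for an external type $K$ over $\Xi$ and a type $b$ over
$\Xi.K\mid\Theta$, a type $\prod_K b$ over $\Xi\mid\Theta$, with abstraction,
application, and $\beta$- and $\eta$-rules;
\item types $\Id_a(t,u)$ and terms $\refl:\Id_a(t,t)$.
\end{itemize}
Strict positivity is expressed by the absence of any other function types.

In addition we allow countably many \textbf{elimination rules}. These introduce
terms, and impose no equations except commutation with substitution. They are of
two kinds; in stating them we suppress the context $\Xi\mid\Theta$.

\textbf{Path induction} has premises
\[ a\type,\qquad t:a,\qquad x:a,\,p:\Id_a(t,x)\vdash C\type,\qquad d:C(t,\refl), \]
and introduces two terms,
\[ x:a,\,p:\Id_a(t,x)\vdash j:C \qquad\text{and}\qquad \beta:\Id(j(t,\refl),d). \]

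A \textbf{recursion rule} has a finite list of premises, each a type or term
(external or not) that may bind variables, and introduces a term of a specified
type $T$. The premises and $T$ must be formed by the basic rules. We require $T$
to be contractible in the ambient type theory for all values of the premises, in
every context $\Delta\in\E$. The rule may be applied whenever the ambient types
and terms it mentions are external.

\begin{eg}\label{eg:rec}
From premises $k:\NN\vdash C(k)\type$, $z:C(0)$ and
$k:\NN,\,y:C(k)\vdash s:C(k+1)$, where $k$ is external, we form
\[ T=\textstyle\sum_{f:\prod_k C(k)}\Id(f0,z)\times\prod_k\Id\bigl(f(k+1),s(k,fk)\bigr). \]
This gives induction on $\NN$ into the types being defined. External coproducts,
$\mathsf W$-types and identity types are handled in the same way. Since $\JJ$ is
contractible, there is also a rule with premises $i:\JJ\vdash C(i)\type$ and
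$d:C(0)$, and with
\[ T=\textstyle\sum_{f:\prod_iC(i)}\Id(f0,d). \]
We call it \textbf{$\JJ$-induction}.

For an external circle or pushout, the computation rule itself mentions
operations on paths. We make $T$ basic by adding the conclusions of the
necessary path inductions as further premises. These range over contractible
types, so $T$ remains contractible. When the rule is used, they are instantiated
by actual path inductions.
\end{eg}

A \textbf{model} consists of a contextual category for each external $\Xi$,
strictly functorial in $\Xi$ and equipped with operations for all these rules.
Omitting the elimination rules gives the notion of \textbf{basic model}. Each
notion is described by a countable generalized algebraic theory.

\begin{defn}
A \textbf{signature} $S$ is a finite list of declarations, and $\cC_S$ is the
model freely generated by them. Each declaration has one of the following forms,
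where $\Xi\mid\Theta$, $a$ and $b$ belong to the model generated by the earlier
declarations.
\begin{itemize}
\item A \textbf{sort} is a new type $X$ over $\Xi\mid\Theta$.
\item A \textbf{constructor} is a new term $c:a$ over $\Xi\mid\Theta$.
\item A \textbf{line} between types $a$ and $b$ over $\Xi\mid\Theta$ is a new
type $E$ over $\Xi.\JJ\mid\Theta$, with $E(0)\equiv a$ and $E(1)\equiv b$.
\end{itemize}
A signature is \textbf{basic} if it is formed using only the basic rules.
\end{defn}

Path constructors are simply constructors whose type is an identity type. Lines
express paths between sorts. We also write $\cC_S$ for the countable category of
all contexts $\Xi\mid\Theta$ and all substitutions, and we often abbreviate
$\Xi\mid\Theta$ to $\Theta$.

\begin{eg}
The usual presentations of coproducts, pushouts, natural numbers, indexed
$\mathsf W$-types, truncations, the James construction and localizations are
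basic signatures. So are those of the Cauchy reals and the surreal numbers
in~\cite[Chapter 11]{hottbook}. The torus is basic except for its last
constructor. The syntax of type theory in~\cite{ak} uses path induction in the
types of some of its path constructors. The type of countable ordinal notations
in~\cite[\S9]{ls} uses induction on $\NN$ and on a coproduct.
\end{eg}

\section{Algebras in type theory}\label{sec:alg}

From now on $m\geq n$. Each elimination rule determines an object $\Prem_m$ of
$\E_k$ classifying the values of its premises. Here external types range over
the constant object $U_n$, and other types over $\cU_m$. There is a fibration
$\Concl_m\to\Prem_m$ classifying the possible values of the terms that the rule
introduces.

\begin{lem}\label{lem:concl}
The fibration $\Concl_m\to\Prem_m$ is acyclic.
\end{lem}
\begin{proof}
For path induction, its fibre is the homotopy fibre over $d$ of the evaluation
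map $\prod_{x,p}C(x,p)\to C(t,\refl)$. This map is an equivalence, by path
induction and function extensionality in $\E_k$. For a recursion rule, the basic
type formers are computed levelwise. So each level of the fibration is an
instance of $T$ in $\E$, and is acyclic by assumption.
\end{proof}

We choose a section $e$ of each of these fibrations. For $\E$ and $m=n$ we take
the one given by the ambient eliminator. By Lemma~\ref{lem:concl} it extends to
$\E_2$, and then successively along the inclusions
$\Prem_m\subseteq\Prem_{m+1}$. Forgetting levels gives the sections for $\E_1$
and $\E$. Our results hold for any such choices.

For $\Delta\to\Gamma$ in $\E_k$, put $\Xi_\Delta=\Delta\times_\Gamma\Xi$. There
is a model $\cT_m(\Delta)$ whose contexts over $\Xi$ are the telescopes $\Phi$
of $\cU_m$-valued types over $\Xi_\Delta$. We write $|\Phi|$ for the total
object of such a telescope, so that $|\Phi|\to\Delta$ is a fibration. An
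instance of the premises of a rule over $\Phi$ gives a map $|\Phi|\to\Prem_m$,
and we interpret the rule by composing with $e$. Pullback along
$\Delta'\to\Delta$ is a morphism of models
$\cT_m(\Delta)\to\cT_m(\Delta')$.

\begin{defn}
A \textbf{standard algebra} over $\Delta$, of level $m$, is a morphism of models
$\cC_S\to\cT_m(\Delta)$. A \textbf{coded algebra} is a morphism of the
underlying basic models.
\end{defn}

By freeness, a standard algebra is just a list of values for the declarations.
Standard algebras are therefore represented by an object $\Alg_m(S)$ over
$\Gamma$, the expected iterated $\Sigma$-type. A sort, a constructor and a line
contribute respectively the factors
\[ \textstyle\prod_{\xi,\theta}\cU_m,\qquad \prod_{\xi,\theta}a,\qquad
\prod_{\xi,\theta}\{E:\JJ\to\cU_m\mid E(0)=a,\ E(1)=b\}, \]
where the equalities are strict. Each factor is a fibration. Hence so is
$\Alg_m(S)\to\Alg_m(S')$ for any initial segment $S'$ of $S$. Our choices give
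inclusions $\Alg_n(S)\subseteq\Alg_m(S)$.

When formed in $\E_2$, this object is a tower of fibrations over $\Gamma$, which
we write as an ambient telescope
\[ H:\Alg_m(S);\qquad D:\Disp_m(H);\qquad R:\Rel_m(H,D). \]
From here on $\Alg_m(S)$ denotes the bottom level. An element $D$ is a
\textbf{displayed algebra}: it gives a motive for each sort and a method for each
constructor. An element $R$ gives a relation between each sort and its motive,
and proofs that the constructors respect these relations.

\begin{defn}
A type $(a,a^D,a^R)$ is \textbf{functional} if $\sum_{u:a^D(x)}a^R(x,u)$ is
contractible for every $x:a$. The type $\Sec_m(H,D)$ of \textbf{sections} of $D$
consists of those $R:\Rel_m(H,D)$ in which all sorts and lines are functional,
at all values of their arguments.
\end{defn}

The \textbf{induction principle} for $H$ asserts that every displayed algebra
has a section.

\begin{eg}
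For a $\mathsf W$-type, a functional relation $R(w,u)$ is equivalent to
$\Id(sw,u)$ for a dependent function $s$. The statement that $\mathsf{sup}$
respects $R$ then becomes the computation rule
\[ \Id\bigl(s(\mathsf{sup}(a,f)),\ \mathsf{sup}^D(a,f,s\circ f)\bigr). \]
We compare the two styles in general in \S\ref{sec:kk}.
\end{eg}

\section{Loose algebras}\label{sec:loose}

We now forget the universes as well as the chosen eliminators.

\begin{defn}
Let $\Delta\to\Gamma$ in $\E_k$. A \textbf{loose algebra} over $\Delta$ is a
functor $A:\cC_S\to\E_k$ that restricts to $\Xi\mapsto\Xi_\Delta$ on external
contexts, with the following properties and structure.
\begin{enumerate}[label=(L\arabic*)]
\item For $f:\Theta'\to\Theta$ and a type $a$ over $\Theta$, the map
$A(\Theta'.a[f])\to A\Theta'\times_{A\Theta}A(\Theta.a)$ is
invertible.\label{L1}
\item Writing $p:A(\Xi.K\mid\Theta)\to A(\Xi\mid\Theta)$ for the projection, the
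transpose of application
$A(\Xi\mid\Theta.\prod_Kb)\to p_*A(\Xi.K\mid\Theta.b)$ is
invertible.\label{L2}
\item There are given isomorphisms
$A(\Theta.a.a.\Id_a)\cong A(\Theta.a)^I_{A\Theta}$ over $A(\Theta.a.a)$. They
commute with substitution and take $\refl$ to the constant path.\label{L3}
\end{enumerate}
A \textbf{morphism} is a natural transformation that is the identity on external
contexts and commutes with the isomorphisms of~\ref{L3}. We call $A$
\textbf{$m$-small} if every map $A\Theta\to\Delta$ is $m$-small.
\end{defn}

No condition is needed for $1$ and $\Sigma$, since their $\eta$-rules already
give isomorphisms in $\cC_S$. No condition is imposed on eliminators. Every
coded algebra has an underlying loose algebra.

\begin{defn}
The \textbf{gap maps} of a morphism $A\to B$ are the maps
\[ A(\Theta.a)\to A\Theta\times_{B\Theta}B(\Theta.a), \]
one for each type $a$ of $\cC_S$. The morphism is a \textbf{fibration} or an
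\textbf{acyclic fibration} if all its gap maps are. It is a \textbf{weak
equivalence} if every $A\Theta\to B\Theta$ is. A loose algebra is
\textbf{fibrant} if every $A(\Theta.a)\to A\Theta$ is a fibration.
\end{defn}

\begin{lem}\label{lem:formal}\leavevmode
\begin{enumerate}
\item Loose algebras over $\Delta$ have all small limits, computed pointwise in
the slices over the objects $\Xi_\Delta$. Fibrations and acyclic fibrations are
closed under composition and pullback.
\item For $\sigma:\Delta'\to\Delta$, pointwise pullback $\sigma^*$ of loose
algebras has a right adjoint $\sigma_*$, given by pointwise pushforward. This
preserves acyclic fibrations, and preserves fibrations if $\sigma$ is a
fibration.
\item A loose algebra over a chain $\Delta$ in $\E_k$ is the same as loose
algebras $A_i$ over $\Delta_i$ in $\E$ with morphisms
$A_i\to A_{i-1}|_{\Delta_i}$. It is fibrant exactly when $A_0$ is fibrant and
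these morphisms are fibrations.\label{f3}
\end{enumerate}
\end{lem}
\begin{proof}
Let $q:(\Xi.K)_\Delta\to\Xi_\Delta$ be the projection and put $Z=A\Theta$. The
objects in \ref{L2} and~\ref{L3} can be written as
\[ p_*Y=Z\times_{q_*q^*Z}q_*Y\qquad\text{and}\qquad Y^I_Z=Z\times_{Z^I}Y^I, \]
with powers taken over $\Xi_\Delta$. So the definition involves only finite
limits in the slices over external contexts, powers by $I$, and pullback and
pushforward along external maps. These operations commute with limits. By the
Beck--Chevalley isomorphisms they also commute with pullback and pushforward
along the maps $\Xi_{\Delta'}\to\Xi_\Delta$, compatibly with the units and
counits, and they are computed levelwise. This gives the limits, the adjunction
and the description in~\eqref{f3}.

The gap map of a pullback is a pullback of a gap map. That of a composite is a
gap map followed by a pullback of one. The gap maps of $\sigma_*f$ are the
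pushforwards of those of $f$. Finally, the condition for fibrancy
in~\eqref{f3} is the definition of a Reedy fibration.
\end{proof}

For $A$ over $\Delta$ and a morphism $D\to\sigma^*A$, we put
$\Pi_\sigma D=A\times_{\sigma_*\sigma^*A}\sigma_*D$. Then $\Pi_\sigma$ is right
adjoint to $\sigma^*$ on algebras over $A$, and has the same preservation
properties as $\sigma_*$.

A \textbf{cylinder} is a fibrant loose algebra $B$ over $\Delta\times I$. We
write $B|_0$ and $B|_1$ for its ends, and $\rho:\Delta\times I\to\Delta$ for the
projection. In particular, a path in $\Alg_m(S)$ gives a cylinder.

\begin{lem}\label{lem:htpy}\leavevmode
\begin{enumerate}
\item A fibration between fibrant loose algebras is acyclic if and only if it is
a weak equivalence.\label{h1}
\item For a cylinder $B$, the map $\rho_*B\to B|_0\times B|_1$ is a fibration,
and each $\rho_*B\to B|_i$ is an acyclic fibration.\label{h2}
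\item A morphism of $m$-small fibrant loose algebras factors, through an
$m$-small one, as a weak equivalence followed by a fibration.\label{h3}
\end{enumerate}
\end{lem}
\begin{proof}
In~\eqref{h1}, acyclicity of the gap maps makes each $A\Theta\to B\Theta$ an
acyclic fibration, by induction on the length of $\Theta$. The converse follows
from right properness and 2-out-of-3.

In~\eqref{h2}, a lifting problem from a monomorphism $j$ to a gap map transposes
to a lifting problem against $B(\Theta.a)\to B\Theta$. Its left side is the
pushout product of $j$ with $\partial I\to I$ in the first case, and with an
endpoint in the second. So~\ref{E2} applies.

For~\eqref{h3}, put $B^I=\rho_*\rho^*B$ and factor $A\to B$ through
$P=A\times_BB^I$. By~\eqref{h2}, the map $A\to P$ is a section of an acyclic
fibration, and $P\to A\times B\to B$ is a composite of fibrations.
\end{proof}

\section{Straightening}\label{sec:straight}

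To return from loose algebras to type theory, we first restore the codes and
then correct the eliminators. Both steps take place in any of the $\E_k$.

\begin{lem}\label{lem:code}
Every $m$-small fibrant loose algebra $A$ over $\Delta$ is isomorphic to a coded
algebra of level $m$. If such a coded algebra and isomorphism are already given
over a subobject $\Delta'\subseteq\Delta$, they can be extended to $\Delta$.
\end{lem}
\begin{proof}
Define a model $\cC'$ over $\cC_S$ as follows. A type is a type $a$ of $\cC_S$
together with a code in $\cU_m$ for $A(\Theta.a)\to A\Theta$. A context is a
telescope of these. Terms, including the eliminators, are those of $\cC_S$. We
substitute into a code by pasting it with the square of~\ref{L1}. Codes for the
constituents of a compound type give a code for that type: apply the
corresponding operation of $\cU_m$, and use the isomorphism supplied by the
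$\eta$-rules, by~\ref{L2} or by~\ref{L3}. These operations commute with
substitution.

The codes in a context of $\cC'$ identify $A\Theta$ with the total object of a
telescope. Transporting the values of $A$ on terms along these identifications
gives a morphism of basic models $\cC'\to\cT_m(\Delta)$. It therefore suffices
to find a section of $\cC'\to\cC_S$.

By freeness we can do so one declaration at a time. A constructor requires no
choice. For a sort, use~\ref{U2} to choose a code extending the one given over
$\Delta'$. For a line, the code is prescribed over $\Delta'$ and at its two
ends. Inductively all earlier codes extend the given ones, so these
prescriptions agree where they overlap, and we apply~\ref{U2} to their union.
\end{proof}

The next theorem is the central step of the paper.

\begin{thm}\label{thm:extend}
Let $W\subseteq Y$ be an acyclic cofibration over $\Gamma$ in $\E_k$, and let
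$Z\subseteq Y$ be any subobject. Let $A$ be a coded algebra over $W$ that is
standard over $W\cap Z$. Then $A$ extends to a coded algebra over $Y$, of the
same level, that is standard over $Z$.
\end{thm}
\begin{proof}
Form the pullback of basic models
\[ \cP=\cC_S\times_{\cT_m(W)}\cT_m(Y) \]
along $A$. A context of $\cP$ is a pair $(\Theta,\Phi)$ in which $\Phi$
restricts over $W$ to $A\Theta$, and similarly for types and terms. We first
give $\cP$ eliminators.

Suppose given premises for an elimination rule over $(\Theta,\Phi)$. In the
first component we apply the rule of $\cC_S$. The second component of the
premises gives a map $g:|\Phi|\to\Prem_m$, which has two partial lifts to
$\Concl_m$:
\begin{itemize}
\item over $W$, the value under $A$ of the conclusion formed in $\cC_S$;
\item over $Z$, the composite $e\circ g$.
\end{itemize}
They agree over $W\cap Z$ because $A$ is standard there. So they define a lift
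over $W\cup Z$. By Lemma~\ref{lem:concl} we may fix, once for each rule, an
extension operator on $\Concl_m\to\Prem_m$. Applying it gives a lift on all of
$|\Phi|$, which we take as the second component of the conclusion.

A substitution in $\cP$, external or not, induces a map $|\Phi'|\to|\Phi|$ over
$Y$. The partial lift for the substituted premises is the pullback of the
original partial lift along this map. By naturality of the extension operator,
our eliminators commute with substitution. Thus $\cP$ is a model, and both
$\cP\to\cC_S$ and the composite $\cP\to\cT_m(Y)\to\cT_m(Z)$ are morphisms of
models.

We now construct a section of $\cP\to\cC_S$, one declaration at a time. Suppose
the context of the next declaration has been lifted to $(\Theta,\Phi)$. Since
$|\Phi|\to Y$ is a fibration, the inclusion $j:|\Phi|\times_YW\to|\Phi|$ is an
acyclic cofibration. For a sort, extend its value under $A$ along $j$, using the
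fibrancy of $\cU_m$. For a constructor $c:a$, extend its value by lifting $j$
against $|\Phi.a|\to|\Phi|$. For a line, the value is prescribed over $W$ and at
both ends. We extend it along the pushout product of $j$ with $1+1\to\JJ$, again
using the fibrancy of $\cU_m$.

The composite $\cC_S\to\cP\to\cT_m(Y)$ is the required algebra.
\end{proof}

\begin{cor}\label{cor:straight}
Let $A$ be an $m$-small fibrant loose algebra over $\Delta$, whose restriction
to $\Delta'\subseteq\Delta$ underlies a standard algebra $A'$ of level $m$. Then
there is a coded cylinder $B$ of level $m$ such that $B|_1\cong A$, the algebra
$B|_0$ is standard, and $B$ is constant at $A'$ over $\Delta'\times I$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:code} we may take $A$ to be coded and to extend $A'$. Pull it
back to $W=(\Delta\times\{1\})\cup(\Delta'\times I)$, and apply
Theorem~\ref{thm:extend} with $Y=\Delta\times I$ and $Z=\Delta\times\{0\}$.
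\end{proof}

\section{Typal initial algebras}\label{sec:initial}

We now work over objects of $\E$. A loose algebra \textbf{with fillers} has a
chosen solution to every lifting problem from a generating acyclic cofibration
to a map $A(\Theta.a)\to A\Theta$. Morphisms of such algebras must preserve the
choices. For use in \S\ref{sec:judg}, we also let $\cQ(B)$ be the category of
morphisms $A\to B$ with an extension operator on each gap map. Its morphisms are
the maps over $B$ that commute with the operators.

\begin{lem}\label{lem:initial}
Let $\Delta$ be an $m$-small object over $\Gamma$. The category of loose
algebras with fillers over $\Delta$ has an initial object, and it is $m$-small.
The same is true of $\cQ(B)$ for any $m$-small loose algebra $B$ over $\Delta$.
\end{lem}
\begin{proof}
Both categories are locally small and complete, since fillers and extension
operators on a limit can be defined componentwise. We show that each object $A$
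has an $m$-small subobject. The $m$-small objects form a set up to isomorphism,
so an initial object then exists by~\cite[Theorem V.6.1]{maclane}. It has no
proper subobjects, and hence is $m$-small.

Consider the disjoint union of the sets $A\Theta(c)$, for $\Theta$ in $\cC_S$
and $c$ in the site. It carries the following partial operations.
\begin{itemize}
\item Constants, for the elements of each $\Xi_\Delta(c)$.
\item Restriction along maps of the site, the action of substitutions, and
evaluation of paths at elements of $I(c)$.
\item Amalgamation of matching families.
\item The inverses of the comparison maps in \ref{L1}--\ref{L3}. For~\ref{L1}
the input is a compatible pair. For~\ref{L2} it is an element of $A\Theta(c)$,
lying over a given $\xi\in\Xi_\Delta(c)$, with a compatible family indexed by
the maps $g:c'\to c$ and the elements of $K$ over $\xi g$. For~\ref{L3} it is
similar, with $I$ in place of $K$.
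\item In the first category, for each type $a$, each generating acyclic
cofibration $K\to L$ and each element of $L$, the value of the chosen filler at
that element. The input is a family indexed by the elements of $K$ and $L$.
\item In the second category, for each element of $B(\Theta.a)(c)$ and each
sieve on $c$, the extension of partial lifts defined on that sieve.
\end{itemize}
A subset closed under these operations is a subobject in the category concerned.
Indeed, the first three items make it a diagram of subsheaves. Its comparison
maps are injective because those of $A$ are, and surjective by the fourth item.
The last two items give it the additional structure.

Since $\cC_S$ is countable and each $\Xi_\Delta$ is $m$-small, there are fewer
than $\kappa_m$ operations, each of arity less than $\kappa_m$. As $\kappa_m$ is
inaccessible, the least closed subset has cardinality less than $\kappa_m$.
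\end{proof}

Adapting the terminology of~\cite{ls}, we call a bounded fibrant loose algebra
$A$ \textbf{typal initial} if every fibration $D\to A$ with $D$ bounded has a
section that is a morphism of loose algebras. Let $F$ denote the initial loose
algebra with fillers over $\Gamma$. It is $m$-small whenever $\Gamma$ is.

\begin{thm}\label{thm:stable}
For every $\sigma:\Delta\to\Gamma$, the loose algebra $\sigma^*F$ is typal
initial.
\end{thm}
\begin{proof}
First let $D\to F$ be any fibration. Given a lifting problem from a generating
acyclic cofibration to $D(\Theta.a)\to D\Theta$, project it to $F$, take the
chosen filler there, and lift the result through the gap map. This equips $D$
with fillers that are preserved by $D\to F$. Initiality gives a section.

Next suppose that $\sigma$ is a fibration, and let $D\to\sigma^*F$ be a
fibration. Then $\Pi_\sigma D\to F$ is a fibration, so it has a section. Its
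transpose is a section of $D$.

In general, factor $\sigma$ as an acyclic cofibration $\Delta\to\Delta'$
followed by a fibration $\tau:\Delta'\to\Gamma$. Let $D\to\sigma^*F$ be a
fibration with $D$ bounded. By Lemma~\ref{lem:formal}\eqref{f3}, the pair
$(D,\tau^*F)$ is a bounded fibrant loose algebra over the object
$W=(\Delta\to\Delta')$ of $\E_1$. The inclusion of $W$ into the constant chain
$Y=\Delta'$ is an acyclic cofibration. Apply Lemma~\ref{lem:code}, and then
Theorem~\ref{thm:extend} with $Z=\emptyset$. Since $W_0=Y_0$, the result is a
fibration $D'\to\tau^*F$ restricting to $D$ over $\Delta$. It has a section by
the previous case, and this restricts to a section of $D$.
\end{proof}

\begin{cor}\label{cor:small}
Every fibration $F\Theta\to\Gamma$ is essentially $n$-small.
\end{cor}
\begin{proof}
Any two typal initial algebras $A$ and $B$ over the same base are weakly
equivalent. For sections of the projections from $A\times B$ give maps
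$f:A\to B$ and $g:B\to A$. The pullback of the fibration $A^I\to A\times A$
along $(1,gf)$ has a section, which is a homotopy from $1$ to $gf$. The same
argument applies to $fg$.

Now let $\sigma:L\to\Gamma$ with $L$ an $n$-small object. The initial loose
algebra with fillers over $L$ is $n$-small by Lemma~\ref{lem:initial}. It is
typal initial by the first paragraph of the preceding proof. Hence it is weakly
equivalent to $\sigma^*F$, and Lemma~\ref{lem:local} applies.
\end{proof}

\section{Induction in a universe}\label{sec:induction}

Call a fibrant loose algebra over $\Gamma$ \textbf{homotopy initial} if it
receives a weak equivalence from $F$.

\begin{lem}\label{lem:ends}
If one end of a bounded cylinder over $\Gamma\times I$ is homotopy initial, so
is the other.
\end{lem}
\begin{proof}
Let $B$ be the cylinder. Since $F$ is typal initial, a weak equivalence
$F\to B|_i$ lifts through the acyclic fibration $\rho_*B\to B|_i$. Compose the
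lift with the acyclic fibration to the other end.
\end{proof}

\begin{thm}\label{thm:small}
There is a homotopy initial standard algebra $H:\Gamma\to\Alg_n(S)$.
\end{thm}
\begin{proof}
Choose $m$ so that $\Gamma$ is $m$-small. Corollary~\ref{cor:straight}, applied
to $F$ with $\Delta'=\emptyset$, gives a standard algebra of level $m$. It is
homotopy initial by Lemma~\ref{lem:ends}. We move it into $U_n$ one declaration
at a time.

Suppose $H:\Gamma\to\Alg_m(S)$ is homotopy initial, and that its restriction to
an initial segment $S'$ lies in $\Alg_n(S')$. We claim that the value of the
next declaration is joined by a path to a value of level $n$. For a constructor
there is nothing to do. For a sort $X$ over $\Theta$, both $H\Theta$ and
$H(\Theta.X)$ are essentially $n$-small over $\Gamma$, by
Corollary~\ref{cor:small}. Since $U_n$ is closed under $\Sigma$ and $\Id$, the
fibres of $H(\Theta.X)\to H\Theta$ are essentially $n$-small too. The path
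exists by univalence and function extensionality. For a line, the two ends
already lie in $U_n$. By univalence, $U_n\to U_m$ induces equivalences on path
types, and hence on types of lines with given ends. This proves the claim.

Let $S''$ be $S'$ followed by this declaration, and lift the path along the
fibration $\Alg_m(S)\to\Alg_m(S'')$. The new algebra is homotopy initial by
Lemma~\ref{lem:ends}, and its restriction to $S''$ has level $n$.
\end{proof}

\begin{thm}\label{thm:induction}
Let $H:\Gamma\to\Alg_n(S)$ be homotopy initial, and let $\Gamma$ be $m$-small.
Then there is an ambient term
\[ \Gamma,\ D:\Disp_m(H)\vdash R:\Sec_m(H,D). \]
Moreover, the underlying morphism of loose algebras $R\to H$ in this context is
an acyclic fibration.
\end{thm}
\begin{proof}
Let $\Delta=\Gamma.\Disp_m(H)$, and pull $F$ and $H$ back to $\Delta$ without
changing notation. Weak equivalences between fibrations are stable under
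pullback, so we still have a weak equivalence $w:F\to H$. The generic displayed
algebra is a standard algebra over the constant object $\Delta$ of $\E_1$. By
Lemma~\ref{lem:formal}\eqref{f3} it gives a fibration $D\to H$ of $m$-small
loose algebras.

By Theorem~\ref{thm:stable}, the pullback of $D$ along $w$ has a section, so $w$
lifts to a map $F\to D$. Factor this by Lemma~\ref{lem:htpy}\eqref{h3} as a weak
equivalence $F\to P$ followed by a fibration $P\to D$. Then $P\to H$ is a weak
equivalence by 2-out-of-3.

The chain $P\to D\to H$ is an $m$-small fibrant loose algebra over the constant
object $\Delta$ of $\E_2$. It is standard over the subobject
$(\emptyset\to\Delta\to\Delta)$. Corollary~\ref{cor:straight} gives a cylinder
\[ P'\to\rho^*D\to\rho^*H \]
whose end at $1$ is our chain and whose end at $0$ is standard. Its two lower
levels are constant, codes included. So the end at $0$ is a term
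$R:\Rel_m(H,D)$.

The fibration $P'\to\rho^*H$ is a weak equivalence at the end $1$. By right
properness and 2-out-of-3 it is a weak equivalence, and so it is acyclic by
Lemma~\ref{lem:htpy}\eqref{h1}. Its pullback $R\to H$ is therefore acyclic. At a
sort or line $X$, the gap map of $R\to H$ is the family
$\sum_{u:X^D(x)}X^R(x,u)$. Hence $X$ is functional.
\end{proof}

\section{Judgmental computation rules}\label{sec:judg}

Let $S_0$ be a basic initial segment of $S$. Everything above applies to $S_0$
with the empty set of elimination rules. We call the resulting loose algebras
\textbf{basic $S_0$-algebras}. Here coded algebras and standard algebras are the
same thing, and they are represented by the same object $\Alg_n(S_0)$ as before.
Every loose algebra for $S$ restricts to a basic $S_0$-algebra, and restriction
preserves acyclic fibrations.

Call a basic $S_0$-algebra \textbf{cofibrant} if every acyclic fibration onto it
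has a section.

\begin{lem}\label{lem:cofibrant}
Every $A:\Gamma\to\Alg_n(S_0)$ is joined by a path over $\Gamma$ to an algebra
all of whose pullbacks are cofibrant.
\end{lem}
\begin{proof}
Let $Q\to A$ be the initial object of $\cQ(A)$, which exists because $\Gamma$ is
bounded. It is an acyclic fibration, since its gap maps have extension
operators.

For $\sigma:\Delta\to\Gamma$, extension operators pull back, giving a functor
$\sigma^*:\cQ(A)\to\cQ(\sigma^*A)$. We lift $\Pi_\sigma$ to a right adjoint of
it. The gap map of $\Pi_\sigma Q'\to A$ at $a$ is the pushforward of that of
$Q'\to\sigma^*A$ along $\sigma^*A(\Theta.a)\to A(\Theta.a)$. We extend a partial
lift into this pushforward by transposing it, applying the operator of $Q'$, and
transposing back. With this definition, a map into $\Pi_\sigma Q'$ commutes with
the operators exactly when its transpose does. So $\sigma^*$ is a left adjoint,
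and $\sigma^*Q$ is initial in $\cQ(\sigma^*A)$. Taking $\Delta$ to be $n$-small
and using Lemma~\ref{lem:initial}, we see that $Q$ is $n$-small.

We next show that $\sigma^*Q$ is cofibrant, omitting $\sigma^*$ from the
notation. Let $P\to Q$ be an acyclic fibration. The gap map $Y\to Z$ of $P\to A$
at $a$ factors as
\[ Y=P(\Theta.a)\longrightarrow
Y'=P\Theta\times_{Q\Theta}Q(\Theta.a)\longrightarrow
Z=P\Theta\times_{A\Theta}A(\Theta.a). \]
The first map is an acyclic fibration, and the second inherits an extension
operator from $Q$. This operator gives a map $Y^+_Z\to(Y')^+_Z\to Y'$. Lifting
the monomorphism $Y\to Y^+_Z$ against $Y\to Y'$, we obtain an extension operator
on $Y\to Z$ that lies over the one of $Q$. Thus $P\to Q$ becomes a morphism in
the category where $Q$ is initial, and so has a section.

It remains to join $Q$ to $A$. Let
$\iota:\Gamma\times\partial I\to\Gamma\times I$ be the inclusion. The maps
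$Q\to A$ at $0$ and $1_A$ at $1$ form an acyclic fibration
$B\to\iota^*\rho^*A$. Then $\Pi_\iota B\to\rho^*A$ is an acyclic fibration, so
$\Pi_\iota B$ is a cylinder. Since $\iota$ is monic, this cylinder is $n$-small
and has ends $Q$ and $A$. By Lemma~\ref{lem:code} we can code it, extending the
given codes of $A$. This is the required path.
\end{proof}

\begin{thm}\label{thm:judg}
The algebra $H$ of Theorem~\ref{thm:small} can be chosen so that, for every $m$
as in Theorem~\ref{thm:induction}, the map $R\to H$ has a section $s$ that is a
morphism of basic $S_0$-algebras.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:cofibrant} to the restriction of $H$ to $S_0$, and lift the
resulting path along the fibration $\Alg_n(S)\to\Alg_n(S_0)$. The new algebra is
homotopy initial by Lemma~\ref{lem:ends}, so Theorem~\ref{thm:induction} applies
to it. Its restriction to $S_0$ is cofibrant in every context. Hence the
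restriction of the acyclic fibration $R\to H$ has a section.
\end{proof}

Let us spell out what $s$ provides. For each basic type $a$ of $S_0$ it gives a
dependent function
\[ \theta,\ x:a(\theta)\vdash s_a(\theta,x):a^D(\theta,s\theta,x), \]
with a proof that $x$ and $s_a(\theta,x)$ are related by $R$. So $s_a$ is a
function whose graph is the functional relation $R$. It acts componentwise on
$\Sigma$-types and pointwise on $\Pi$-types and paths. Naturality says that for
each constructor $c:a$ of $S_0$,
\[ s_a(\theta,c(\theta))\equiv c^D(\theta,s\theta). \]

\begin{rmk}
For a constructor that mentions no identity types, this is the usual judgmental
computation rule. Otherwise it refers to dependent path types and to the
pointwise action of a function on a path. These are the canonical dependent
identity types and identity applications of~\cite[\S5]{ls}, so the rules are
judgmental in the same sense as there.
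\end{rmk}

\section{Kaposi--Kov\'acs signatures}\label{sec:kk}

The theory of signatures in~\cite[Figures 1 and 2]{kk} has a universe
$\mathsf U$ with a decoding $\El$. It has three function types, each with
application only: large ones with domain in $\mathsf U$, large ones with
external domain, and small ones with external domain. It has two identity types:
a small one $t=_au$ for $a:\mathsf U$, and a large one $a=_{\mathsf U}b$. Each
comes with reflexivity, an eliminator into $\mathsf U$, and a path witnessing
its computation rule. There are no equations besides those of substitution. A
signature $\mathsf S$ is a context of this theory over an ambient context
$\Gamma$.

From $\mathsf S$, Kaposi and Kov\'acs compute ambient types $\mathsf S^A$ of
algebras, $\mathsf S^D(H)$ of displayed algebras, and $\mathsf S^S(H,D)$ of
sections. We take their $\mathsf{Type}_0$ to be $U_n$ and their motives to lie
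in $U_m$. Their sections consist of functions and computation paths, and their
dependent paths are defined by transport. We show that these differences from
\S\ref{sec:alg} do not matter.

We work in the type theory of $\E_2$. Let $\cL$ be the universe of types
$(A,D,R)$ with $A$ in $U_{n+1}$ and $D,R$ valued in $U_{m+1}$. Let $\cV$ be the
universe of those with $A$ in $U_n$ and $D,R$ valued in $U_m$, together with a
proof of functionality at the top level. Both map to $\cU_{m+1}$ by homotopy
embeddings, so both are univalent.

The universe $\cV$ is closed under products over external types, since products
of contractible types are contractible. It is also closed under identity types.
Indeed, $\sum_{p^D}\Id_a(t,u)^R(p,p^D)$ is a type of dependent paths over $p$ in
the contractible family $x\mapsto\sum_va^R(x,v)$.

\begin{defn}
An \textbf{interpretation} $M$ consists of a type $V:\cL$, a map
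$\El:V\to\cV$, and an operation for each type former and term former listed
above. Here $\mathsf U$ is read as $V$, large types range over $\cL$, external
types range over the constant object $U_n$, and binders are read as functions.
It is \textbf{sound} if:
\begin{enumerate}
\item $\El$ is an equivalence;\label{s1}
\item each application operation is an equivalence from the given function type
to the actual dependent product;\label{s2}
\item for both identity types, the sums $\sum_y(x=y)$ are
contractible.\label{s3}
\end{enumerate}
\end{defn}

Since no equations are imposed, interpretations are the elements of a closed
type of $\E_2$. Each signature gives a type $\llbracket\mathsf S\rrbracket_M$
over $\Gamma$, depending on the variable $M$.

\begin{lem}\label{lem:sound}
The type of sound interpretations is contractible.
\end{lem}
\begin{proof}
Choose the components in order. By univalence of $\cL$, the pairs $(V,\El)$
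satisfying~\eqref{s1} form a contractible type. So do the choices of a function
type and application satisfying~\eqref{s2}, by univalence and the closure
properties of $\cL$ and $\cV$. A reflexive relation satisfying~\eqref{s3} is
equivalent to the actual identity type by a unique equivalence preserving
reflexivity~\cite[\S5.8]{hottbook}, so these choices are contractible as well.
Finally, an eliminator with its computation path ranges over a contractible
type, as in Lemma~\ref{lem:concl}.
\end{proof}

The clauses of the three translations in~\cite{kk} are uniform in the
translations of their arguments. So they are the three levels of an
interpretation $M_1$, and $\llbracket\mathsf S\rrbracket_{M_1}$ is the tower
$(\mathsf S^A,\mathsf S^D,\mathsf S^S)$. Let us check that $M_1$ is sound.
\begin{itemize}
\item An element of $V$ is a triple $(A,D,s)$ with $s:\prod_xD(x)$, and $\El$
sends it to the relation $\Id(sx,u)$. By univalence this is an equivalence
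between functions and functional relations.
\item Application is the identity at the two lower levels. At the top level it
is, for the three function types respectively, extension from $(sx,\refl)$ to
all of $\sum_u\Id(sx,u)$ by path induction, the identity, and pointwise
evaluation of a path between functions. Each is an equivalence.
\item The type $t=_au$ has an eliminator into $V$, and by the first item $V$
contains the actual identity types up to equivalence. The usual proof then shows
that $\sum_u(t=_au)$ is contractible.
\item When the paths at lower levels are reflexivity, each level of
$a=_{\mathsf U}b$ reduces to the identity type between the corresponding
components of $a$ and $b$. So $\sum_b(a=_{\mathsf U}b)$ is contractible at each
level in turn.
\end{itemize}

\begin{thm}\label{thm:kk}
For every Kaposi--Kov\'acs signature $\mathsf S$ over $\Gamma$ there is a term
$\Gamma\vdash H:\mathsf S^A$ such that, for every $m\geq n$ for which $\Gamma$
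is $m$-small, the type $\prod_{D:\mathsf S^D(H)}\mathsf S^S(H,D)$ is inhabited.
\end{thm}
\begin{proof}
We first translate $\mathsf S$ into a signature $S$ in our sense, using path
induction and $\JJ$-induction. The type of each entry of $\mathsf S$ is an
iterated function type ending in $\mathsf U$, in some $\El(a)$, or in some
$a=_{\mathsf U}b$. Uncurry it and list the external arguments first. The entry
then becomes a sort, a constructor or a line, respectively. Small types,
applications and small path inductions translate directly. A term of type
$a=_{\mathsf U}b$ translates to a family $E(i)$ over $\JJ$ with ends $a$ and
$b$, and reflexivity to the constant family.

It remains to translate elimination of such a term, with motive $p(x,z)$ for
$x:\mathsf U$ and $z:a=_{\mathsf U}x$, and with base case $d$. Let $C(i)$ be the
translation of $p$ with $x$ read as $E(i)$ and $z$ as $E(i\wedge{-})$. Then
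$d:C(0)$, and $\JJ$-induction gives $f:\prod_iC(i)$ and $\beta:\Id(f0,d)$. The
result of the elimination is $f1$. If $E$ is constant, so is $C$. In that case a
second $\JJ$-induction, on the family $\Id(fi,d)$ and starting from $\beta$,
gives the computation path.

The same formulas, with the chosen sections $e$, define an interpretation $M_0$.
It has $V=\cV$, the actual products and small identity types, and the type of
maps $\JJ\to\cV$ with given ends as $a=_{\mathsf U}b$. It is sound because
$\cV^\JJ$ is a path object. By induction on expressions, the two lower levels of
$\llbracket\mathsf S\rrbracket_{M_0}$ are $\Alg_n(S)$ and $\Disp_m$, up to
currying. The top level is $\Sec_m$, except that the proof of functionality of
each line has prescribed values at its ends. An inhabited family of propositions
is an acyclic fibration, so these proofs can be adjusted, in order, to have the
prescribed values. Hence Theorems~\ref{thm:small} and~\ref{thm:induction} give
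an algebra $H_0$ satisfying the conclusion with $M_0$ in place of $M_1$.

The bottom levels of $M_0$, of $M_1$, and of the type of sound interpretations
do not depend on $m$. Using Lemma~\ref{lem:sound}, choose proofs of soundness
and a path from $M_0$ to $M_1$ at the bottom level. For each $m$, the proofs
extend to $\E_2$ because soundness is an inhabited proposition. The path then
extends by Lemma~\ref{lem:sound}. We obtain towers of fibrations
$\llbracket\mathsf S\rrbracket_{M_t}$ over $\Gamma\times I$, all with the same
bottom level.

Extend $H_0$ to a section $H_t$ of this bottom level, and put $H=H_1$. For each
$m$, the statement that every displayed algebra over $H_t$ has a section is a
fibration over $\Gamma\times I$. It has a section at $t=0$, hence also at $t=1$.
\end{proof}

\section{Summary}\label{sec:summary}

We collect the results in one place. Let $\E$ be a type-theoretic model topos,
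with the hierarchy of univalent universes $U_0,U_1,\dots$ determined by a
sequence of sufficiently large inaccessible cardinals. Let $\Gamma$ be any
context of the resulting model of type theory.

\begin{thm}
Let $S$ be a signature over $\Gamma$ whose external types lie in $U_n$, and let
$S_0$ be a basic initial segment of $S$.
\begin{enumerate}
\item There is an algebra $\Gamma\vdash H:\Alg_n(S)$, so that all its sorts take
values in $U_n$, with the following two properties.
\item For all sufficiently large $m$ there is an eliminator
$\Gamma,\,D:\Disp_m(H)\vdash R:\Sec_m(H,D)$.
\item The functions determined by this eliminator can be chosen to satisfy the
computation rules of all constructors in $S_0$ judgmentally.
\end{enumerate}
\end{thm}
\begin{proof}
Combine Theorems~\ref{thm:small}, \ref{thm:induction} and~\ref{thm:judg}.
\end{proof}

By cumulativity, this allows motives in any universe. All the data are terms in
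the generic context of parameters, so their instances are strictly stable under
substitution and no further coherence theorem is needed. Since $H$ is itself an
ambient term, it may be used in the external types of later signatures. Together
with Theorem~\ref{thm:kk} and the presentation theorem of~\cite{shulman}, we
obtain the following.

\begin{thm}
Given a sequence of sufficiently large inaccessible cardinals, every
Grothendieck $(\infty,1)$-topos is presented by a model of homotopy type theory
in which each strict univalent universe is closed under:
\begin{enumerate}
\item all higher inductive-inductive types of Kaposi and Kov\'acs, with their
induction principles;
\item the types given by all signatures of \S\ref{sec:sig}, including those
whose constructors use eliminators of previously defined types;
\item with judgmental computation rules in the sense of \S\ref{sec:judg}, the
types given by all basic signatures. These include pushouts, indexed
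$\mathsf W$-types, truncations, James constructions, localizations and the
Cauchy reals.\qed
\end{enumerate}
\end{thm}

\begin{thebibliography}{CCHM18}

\bibitem[ACD+18]{acdkf}
T.~Altenkirch, P.~Capriotti, G.~Dijkstra, N.~Kraus, and F.~Nordvall Forsberg.
Quotient inductive-inductive types. In \emph{FoSSaCS}, 2018.

\bibitem[AK16]{ak}
T.~Altenkirch and A.~Kaposi. Type theory in type theory using quotient inductive
types. In \emph{POPL}, 2016.

\bibitem[CS20]{cs}
P.~Capriotti and C.~Sattler. Higher categories of algebras for higher inductive
definitions. Abstract, \emph{TYPES}, 2020.

\bibitem[Car86]{cartmell}
J.~Cartmell. Generalised algebraic theories and contextual categories.
\emph{Ann. Pure Appl. Logic}, 32:209--243, 1986.

\bibitem[CH19]{ch}
E.~Cavallo and R.~Harper. Higher inductive types in cubical computational type
theory. In \emph{POPL}, 2019. See also arXiv:1801.01568.

\bibitem[CCHM18]{cchm}
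C.~Cohen, T.~Coquand, S.~Huber, and A.~M\"ortberg. Cubical type theory: a
constructive interpretation of the univalence axiom. In \emph{TYPES 2015},
LIPIcs, 2018.

\bibitem[CH\"oS26]{chos}
T.~Coquand, J.~H\"ofer, and C.~Sattler. Constructive higher sheaf models with
applications to synthetic mathematics. arXiv:2605.15126, 2026.

\bibitem[CHM18]{chm}
T.~Coquand, S.~Huber, and A.~M\"ortberg. On higher inductive types in cubical
type theory. In \emph{LICS}, 2018. arXiv:1802.01170.

\bibitem[CHS22]{chs}
T.~Coquand, S.~Huber, and C.~Sattler. Canonicity and homotopy canonicity for
cubical type theory. \emph{Log. Methods Comput. Sci.}, 18(1), 2022.
arXiv:1902.06572.

\bibitem[CRS21]{crs}
T.~Coquand, F.~Ruch, and C.~Sattler. Constructive sheaf models of type theory.
\emph{Math. Structures Comput. Sci.}, 31, 2021.

\bibitem[GS17]{gs}
N.~Gambino and C.~Sattler. The Frobenius condition, right properness, and
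uniform fibrations. \emph{J. Pure Appl. Algebra}, 221, 2017.

\bibitem[KaK20]{kk}
A.~Kaposi and A.~Kov\'acs. Signatures and induction principles for higher
inductive-inductive types. \emph{Log. Methods Comput. Sci.}, 16(1), 2020.
arXiv:1902.00297.

\bibitem[KKA19]{kka}
A.~Kaposi, A.~Kov\'acs, and T.~Altenkirch. Constructing quotient
inductive-inductive types. In \emph{POPL}, 2019.

\bibitem[KL21]{kl}
K.~Kapulkin and P.~LeF.~Lumsdaine. The simplicial model of univalent foundations
(after Voevodsky). \emph{J. Eur. Math. Soc.}, 23, 2021. arXiv:1211.2851.

\bibitem[KoK20]{kok}
A.~Kov\'acs and A.~Kaposi. Large and infinitary quotient inductive-inductive
types. In \emph{LICS}, 2020. arXiv:2006.11736.

\bibitem[LS20]{ls}
P.~LeF.~Lumsdaine and M.~Shulman. Semantics of higher inductive types.
\emph{Math. Proc. Cambridge Philos. Soc.}, 169, 2020. arXiv:1705.07088.

\bibitem[Mac98]{maclane}
S.~Mac~Lane. \emph{Categories for the Working Mathematician}. Springer, second
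edition, 1998.

\bibitem[Sat]{sattler}
C.~Sattler. Signature cwf of Reedy fibrations. Unpublished notes,
\url{https://www.cse.chalmers.se/~sattler/docs/hits/05-variations-equivalent.txt}.

\bibitem[Shu15]{invdia}
M.~Shulman. Univalence for inverse diagrams and homotopy canonicity.
\emph{Math. Structures Comput. Sci.}, 25:1203--1277, 2015.

\bibitem[Shu19]{shulman}
M.~Shulman. All $(\infty,1)$-toposes have strict univalent universes.
arXiv:1904.07004, 2019.

\bibitem[Uem24]{uemura}
T.~Uemura. Higher inductive types in $(\infty,1)$-categories.
arXiv:2410.17615, 2024.

\bibitem[Uni13]{hottbook}
The Univalent Foundations Program. \emph{Homotopy Type Theory: Univalent
Foundations of Mathematics}. Institute for Advanced Study, 2013.

\end{thebibliography}
\end{document}
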